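\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}\newcommand{\sD}{\mathcal D}\newcommand{\sE}{\mathcal E}
\newcommand{\Ham}{\mathsf X}\newcommand{\eps}{\varepsilon}\newcommand{\id}{\mathrm{id}}
\newcommand{\Pic}{\operatorname{Pic}}\newcommand{\rrk}{\operatorname{rrk}}
\newcommand{\Sp}{\operatorname{Sp}}\newcommand{\st}{\mathrm{st}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

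\title{The Oka property of irreducible symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every irreducible symplectic manifold with $b_2\geq7$ is an Oka manifold. This covers all members of the known deformation types. For smooth varieties, it strengthens the Kamenova--Lehn theorem on the vanishing of the Kobayashi pseudometric throughout its range. It includes the manifolds of maximal Picard rank, which ergodic methods cannot reach and which need not carry a holomorphic Lagrangian fibration. For these we construct families of entire curves asymptotic to uniruled divisors. The other manifolds are treated by steering cylinders with rational curves, and by ergodicity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complex manifold $X$ is \emph{Oka} if every holomorphic map from a neighborhood of a compact convex set in $\C^m$ to $X$ can be approximated on that set by entire maps \cite{For}. This is the strongest of the usual negations of hyperbolicity. A connected Oka manifold has vanishing Kobayashi pseudometric, and it is a holomorphic image of the affine space of the same dimension.

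We study this property for irreducible symplectic manifolds. Verbitsky \cite{Ver15,Ver17} proved that they are not hyperbolic when $b_2\geq5$. Kamenova--Lu--Verbitsky \cite{KLV} deduced the vanishing of the pseudometric from the SYZ conjecture when $b_2\geq 13$. Kamenova--Lehn \cite[Theorem~1.1]{KL} lowered this bound to $7$ and allowed singularities. For manifolds, the SYZ conjecture is now a theorem of Engel--Mauri \cite{EM} and OpenAI \cite{OAIa}.

Less is known about stronger properties. Kamenova--Lu \cite{KLu} gave criteria for dominability in the presence of Lagrangian fibrations. Xie--Zhao \cite{XZ} proved that a Baire-generic K3 surface is Oka and found Oka hyperk\"ahler fourfolds. OpenAI \cite{OAIb} then proved that every K3 surface is Oka. Our main result is the following; Theorem~\ref{main} is slightly more precise.

\begin{theorem}\label{intro}
Every irreducible symplectic manifold with $b_2\geq7$ is Oka.
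\end{theorem}

There is no assumption on projectivity, Picard rank or deformation type. The decomposition theorem then gives the following statement, proved in Section~\ref{applications}.

\begin{corollary}\label{decomposition}
A compact K\"ahler holomorphic symplectic manifold is Oka if all its irreducible symplectic factors have $b_2\geq7$.
\end{corollary}

We do not remove the bound on $b_2$, although no manifold violating it is known. Unlike \cite{KL}, we treat singular varieties only when they are holomorphic images of smooth ones.

\subsection{Outline of the argument}

By a theorem of An--Du--Guo--Wang--Xie \cite{ADGWX}, which builds on \cite{OAIb}, it suffices to find local families of entire curves in independent directions through most points. We produce them in two ways.

A manifold of maximal Picard rank has a closed monodromy orbit, so we must work on the manifold itself. A birational model carries a Lagrangian fibration, but families of entire curves in its fibers may run into the indeterminacy locus. We use uniruled divisors instead.

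\begin{example}
Let $C$ be a smooth rational curve on a K3 surface, meeting four disjoint smooth rational curves $C_i$ once each, transversally. Then $2C+\sum C_i$ deforms to a pencil of elliptic curves.

In higher dimension, such configurations sweep out divisors, and the variation of the cross-ratio of the four points obstructs this deformation. A curve at distance $w$ from the divisor misses closing up by about $w$ after each period. If $\zeta$ is the flat coordinate, we therefore let $w$ decay like $c/\zeta$. The accumulated error then stays small, and two such ends can be joined to give a map from $\C^*$.
\end{example}

The example is reminiscent of Boutroux's elliptic asymptotics for Painlev\'e transcendents. We carry it out without assuming that the rational curves are immersed or transversal, using dimension counts in the manner of Ran \cite{Ran}. As in Bogomolov--Tschinkel \cite{BT}, fiberwise multiplication supplies enough uniruled divisors.

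If the Picard rank is not maximal, we follow \cite{KLV,KL} and use ergodicity to move $X$ close to a manifold $X_0$ with Lagrangian fibrations. Semicontinuity is of no use here, so we need a construction that survives small deformations. A cylinder in a fiber of $X_0$ drifts away when $X_0$ is deformed. We cancel the drift by attaching rational curves, chosen one step at a time. This combines the combs of \cite{Kol} with the idea behind the blenders of \cite{BD}. It yields entire curves whose neighborhoods shrink slowly, and two such curves together produce the required families.

\subsection{Organization of the article}

Sections~\ref{symplectic} and~\ref{oka} contain preliminaries on symplectic manifolds and on the Oka property. The two constructions occupy Sections~\ref{uniruled} and~\ref{steering}, which are independent of each other. The main theorem is proved in Section~\ref{proofs}, and consequences are listed in Section~\ref{applications}.

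\subsection*{Conventions}

We write $N=2n$ for the dimension, $\sigma$ for the symplectic form, $q$ for the Beauville--Bogomolov--Fujiki form, and $\Ham_H$ for the Hamiltonian vector field of $H$. In view of \cite{OAIb}, we assume $n\geq2$. \'Etale means locally biholomorphic. Discs $\Delta$ and parameter polydiscs are shrunk when necessary.

\section{Irreducible symplectic manifolds}\label{symplectic}

In this section, $X$ is a projective irreducible symplectic manifold.

\subsection{Lagrangian fibrations}

By \cite{EM,OAIa}, a nontrivial nef isotropic line bundle defines a Lagrangian fibration $f\colon X\to B$. Let $B^\circ$ be the locus over which $f$ is smooth, and let $A$ be a smooth fiber. Locally on $B^\circ$, each $\mu\in H_1(A,\R)$ defines an \emph{action} $w_\mu$, a holomorphic function with $dw_\mu=\int_\mu\sigma$. Its flow is complete and linear on the fibers. The time-one maps $t_\mu$ form a symplectic action of $H_1(A,\R/\Z)$, simply transitive on each fiber.

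A \emph{flow box} for an action is an \'etale map $\C\times\Delta^{N-1}\to X$ with coordinates $(\zeta,y)$, $y=(w,x)$, in which $w$ is the action up to a constant and $\sigma$ becomes
\[
\sigma_\st=d\zeta\wedge dw+\sigma_Z .
\]
Here $\sigma_Z$ is the standard symplectic form in $x\in\C^{N-2}$.

\begin{lemma}\label{fibration}
\leavevmode
\begin{enumerate}
\item Some prime divisor over the discriminant of $f$ is uniruled.
\item A prime divisor dominating $B$ is ample on the general fiber.
\item The very general fiber is isogenous to a product of elliptic curves or to a power of a simple abelian variety of dimension at least two. In the second case, the period map of $f$ is generically immersive.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f$ is equidimensional, deleting a subset of codimension two from $B$ leaves the total space, and hence the base, simply connected.

(1) Otherwise, the general singular fibers have smooth reduction by \cite[Theorem~1.3]{HO}. Near such a fiber, a normalized cyclic base change makes $f$ smooth and is \'etale over $X$. Thus the pullback of $R^1f_*\Q$ extends as a local system outside codimension two, and is trivial. The invariant cycle theorem gives $b_1(X)\neq0$, which is absurd.

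(2) The restriction $H^2(X,\Q)\to H^2(A,\Q)$ has rank one \cite{Ogu}.

(3) We first show that a local monodromy $M$ at a general point $b$ of the discriminant satisfies $\operatorname{rk}(M-1)\leq2$. By generic smoothness, $n-1$ coordinates along the discriminant have pointwise independent Hamiltonian vector fields on $X_b$. The commutative algebraic group they generate has a closed orbit $A'$, an abelian variety of dimension at least $n-1$. Translating an ample line bundle shows that $\Pic^0(X_{b,\mathrm{red}})\to\Pic^0(A')$ is onto. Hence $b_1(X_b)\geq2n-2$. As $H^1(X_b,\Q)$ injects into $H^1(A,\Q)^M$, the bound follows.

Monodromy permutes the isotypic components of $H^1(A,\Q)$ for very general $A$. It does so transitively, by the rank-one statement. If there are several components, some $M$ moves one of them, since local monodromies generate the monodromy group. All components then have dimension two. Finally, $f$ is isotrivial or has maximal variation \cite{Bak}, and in the isotrivial case $A$ is isogenous to a power of an elliptic curve \cite{KLM}.
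\end{proof}

\subsection{Uniruled divisors}

Let $D$ be a uniruled prime divisor. The pullback of $\sigma$ to a covering family of rational curves comes from its parameter space. These \emph{ruling curves} are therefore the leaves of the characteristic foliation of $D$. Their parameter space $Z_D$ has dimension $N-2$ and carries a generically nondegenerate two-form; compare \cite{CMP}.

\begin{lemma}\label{pairs}
Suppose that a general ruling curve $C$ of $D$ meets another uniruled prime divisor $D'$ at $p$. Then a ruling curve $C'$ of $D'$ passes through $p$, and the triples $(C,C',p)$ form a family that is dominant and generically finite over both $Z_D$ and $Z_{D'}$. Moreover, $q(D,D')>0$.
\end{lemma}

\begin{proof}
Take a component of the fiber product over $X$ of the two compactified families that contains $(C,p)$ and dominates $Z_D$. The two-forms from $Z_D$ and $Z_{D'}$ agree on it. Hence it dominates $Z_{D'}$, and the two projections have the same general fibers. These are finite because $C\cap C'$ is finite. Finally, $q(D,D')$ is a positive multiple of $\int_{D\cap D'}(\sigma\bar\sigma)^{n-1}>0$.
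\end{proof}

\section{The Oka property}\label{oka}

Let $X$ be a complex manifold of dimension $N$.

\begin{definition}
A \emph{complete family} near $x$ is a holomorphic map $h\colon W\times\Delta^j\to X$, with $W$ a neighborhood of $x$, which is a locally uniform limit of holomorphic maps $h_\nu\colon W\times\Delta_{R_\nu}^j\to X$ with $h_\nu(y,0)=y$ and $R_\nu\to\infty$. Let $V_x\subset T_xX$ be the span of the initial velocities of the complete families with $j=1$. We call $x$ \emph{flexible} if $V_x=T_xX$. A \emph{strip} is a holomorphic map $\C\times\Delta^{N-1}\to X$.
\end{definition}

Wherever a strip is \'etale, the direction of its first variable lies in $V_x$. Flexibility is an open condition. It is the local approximation property of \cite{ADGWX}.

\begin{theorem}[{\cite[Theorems~1.3 and~1.8]{ADGWX}}]\label{LAP}
If the nonflexible points have $(2N-1)$-dimensional Hausdorff measure zero, then $X$ is Oka.
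\end{theorem}

We will use the following \emph{gluing principle} \cite[Lemmas~2.4 and~2.5]{ADGWX}. Let $\Omega=\Omega_0\cup\Omega_1$ be an open cover of a ball with $\overline{\Omega\setminus\Omega_0}\cap\overline{\Omega\setminus\Omega_1}=\emptyset$, or the product of such a cover of a bounded plane domain with a polydisc. Let $F_i(p,t)$ be holomorphic maps to $X$, for $p\in\Omega_i$ and small $t\in\C^N$. Suppose that, over the overlap, the $F_0(p,\cdot)$ are charts of uniform size and $F_1$ is close to $F_0$. Then the maps $F_i(p,a_i(p))$ glue for suitable holomorphic $a_i$. These are bounded by a constant times the discrepancy, where the constant depends only on the cover and on those charts.

The next two lemmas are variants of arguments in \cite{OAIb,ADGWX}; see also \cite{BL}.

\begin{lemma}\label{transport}
\leavevmode
\begin{enumerate}
\item A point is flexible if and only if it lies in a chart that is a uniform limit of holomorphic maps on arbitrarily large polydiscs.
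\item If $\Psi_t\colon W\to X$, $t\in\C$, is a holomorphic family of \'etale maps with $\Psi_0=\id$, then $d\Psi_t(V_x)\subset V_{\Psi_t(x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h,k$ be complete families, with $h$ one-dimensional, and fix a small $c>0$. Given $R$, choose a polynomial $p$ close to $1$ on $|g|\leq1/2$ and very small on $\{|g|\leq R,\ \Re g\geq1\}$. For large $\nu$, consider
\[
k_\nu\bigl(h_\nu(y+t,c(e^g-1)),\,p(g)\eta\bigr)\ \text{ on }\Re g<2,
\qquad h_\nu(y+t,c(e^g-1))\ \text{ on }\Re g>1.
\]
Both maps are defined for $|g|,|\eta|<R$, and they are close on the overlap. Glue them, and restore the normalization by a small change of $y$. This shows that $k(h(y,c(e^g-1)),\eta)$ is a complete family. Induction gives the chart in (1), and translations in such a chart give the converse. For (2), take $k=\Psi$ and keep $\eta$ fixed.
\end{proof}

\begin{lemma}\label{disc}
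If the boundary of a holomorphic disc $\bar\Delta\to X$ consists of flexible points, so does the disc.
\end{lemma}

\begin{proof}
Thicken the disc to a map $F(g,\eta)$ on the closed unit polydisc in $\C\times\C^N$, with each $F(g,\cdot)$ a small chart. By Lemma~\ref{transport}, we can divide the circle at points $b_j$ so that each arc has a disc neighborhood $U_j$ with the following property: on $U_j\times\bar\Delta^N$, the map $F$ is a limit of maps $F_j$ defined on arbitrarily large polydiscs.

Fix $r<a<r'<1$ and $R>0$. For $j=1,\dots,N$ in turn, perform the automorphism
\[
g'=g+(\eta_j/a)^{n_j},\qquad \eta_j'=\eta_j+(g'/2)^{n_j},
\]
with $n_1\ll\dots\ll n_N$. The composite is close to the identity near $\bar\Delta_r^{N+1}$. It sends $\{|g|\leq3,\ \max|\eta_j|\geq r'\}$ out of the ball $B_R$, as one sees from the first $j$ with $|\eta_j|\geq r'$. Write $(g,\eta)$ for the components of its inverse on $B_R$.

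Let $K$ be the unit disc together with long radial segments starting at the $b_j$. By Mergelyan's theorem, choose a polynomial $\phi$ approximating the retraction $K\to\bar\Delta$. Choose another polynomial $p$ approximating a function $K\to[0,1]$ that equals $1$ on $\bar\Delta$ and $0$ for $|g|\geq2$. Put $\Theta=(\phi(g),p(g)\eta)$.

Then $F(\Theta+(0,t))$ is defined where $g$ is near $K$. Where $g$ lies in the $j$th sector of the complement of $K$, use $F_j(\Theta+(0,t))$. The overlap is mapped into $U_j\times\Delta^N$, so the gluing principle applies. Thus $F|_{\bar\Delta_r^{N+1}}$ is a limit of maps on $B_R$, and Lemma~\ref{transport} finishes the proof.
\end{proof}

\section{Entire curves along uniruled divisors}\label{uniruled}

Let $X$ again be a projective irreducible symplectic manifold. Given a set $\sD$ of uniruled prime divisors, we mark on the normalization of a general ruling curve of $D\in\sD$ the points where it meets the other members. We call $\sD$ \emph{rich} if, for each $D\in\sD$, finitely many marked points define a generically immersive map from a cover of $Z_D$ to some $M_{0,k}$. This forces $k\geq5$.

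\begin{proposition}\label{rich}
If $\sD$ is rich, then every point of every $D\in\sD$ is flexible.
\end{proposition}

Below, $Z$ is a small polydisc in $Z_D$. We repeatedly replace it by a neighborhood of a point outside a nowhere dense analytic subset.

\subsection{Curves with prescribed boundary behavior}

Let $\zeta$ be a coordinate on an immersed disc or annulus in a characteristic curve, depending holomorphically on $x\in Z$. By the coisotropic neighborhood theorem on Stein domains, $(\zeta,x)$ extends to an \'etale chart $(\zeta,w,x)$ with $\sigma=\sigma_\st$, in which the hypersurface is $w=0$.

Consider a family $\Sigma\to X$, over $Z$, of connected bordered nodal curves of genus zero whose components map to characteristic curves. Suppose that the $i$th boundary circle is $|\zeta_i|=\rho$, $w_i=0$, $x_i=\mathrm{const}$ in such a chart. Suppose also that $\Sigma$ lies on the side $|\zeta_i|\leq\rho$, and that $x_i$ is a coordinate on $Z$. Let
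\[
\eta_i=(\alpha_i+\beta_i/\zeta_i)\,d\zeta_i .
\]
An \emph{$\eta$-curve} is a nearby map of the same kind whose boundary annuli are graphs over $\zeta_i$, on which $x_i$ and $w_i\,d\zeta_i-\eta_i$ extend holomorphically to the cap $\{|\zeta_i|\geq\rho\}\cup\{\infty\}$.

Attach $T^*(\text{cap})\times Z$ by translation by $\eta_i$. This turns $\eta$-curves into stable maps of genus zero along which the tangent bundle of the target is symplectic. The usual bound \cite[II.1.7]{Kol}, applied over the versal deformation of the domain, gives the following. If $\eta$ ranges over a linear space of dimension $e$, then
\begin{equation}\label{dimension}
\text{every component of the space of $\eta$-curves has dimension}\ \geq N-3+e.
\end{equation}
By Stokes' theorem, $\sum\beta_i=0$ on this space.

\begin{lemma}\label{order}
Consider a family of $\eta$-curves over $\Delta_u\times Z$, equal to $\Sigma$ at $u=0$, with $\eta=u^m(\eta^0+O(u))$. Let $\theta^0$ be the meromorphic section of the dualizing sheaf of the capped curve $\Sigma$ with the polar parts of $\eta^0_i$ at the points $\infty$. In any chart along an immersed part of $\Sigma$, the curves satisfy
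\[
w\,d\zeta=u^m(\theta^0+O(u)),\qquad \partial_\zeta x=O(u^m).
\]
If $\eta\equiv0$, then $w=0$ and $\partial_\zeta x=0$.
\end{lemma}

\begin{proof}
The pullback of $\sigma$ has a component $\theta$ that is a relative one-form with values in the cotangent bundle of the base. In a chart,
\[
\theta=\bigl(d'w+\sigma_Z(\partial_\zeta x,d'x)\bigr)\,d\zeta,
\]
where $d'$ differentiates along the base. On the caps, $\theta-d'\eta_i$ is holomorphic. In genus zero, this determines $\theta$. Therefore $\theta(\partial_u)=mu^{m-1}\theta^0+O(u^m)$, and the components along $Z$ are $O(u^m)$.

Let $j\leq m$ be maximal with $w=O(u^j)$. The components along $Z$ give $\partial_\zeta x=O(u^j)$. The remaining component gives $\partial_uw\,d\zeta=mu^{m-1}\theta^0+O(u^j)$. Hence $j=m$. If $\eta\equiv0$, this applies for every $m$.
\end{proof}

\begin{lemma}\label{local}
For some $m\geq1$, there is a family of $\eta$-curves over $\Delta_u\times Z$, equal to $\Sigma$ at $u=0$, in each of the following cases.
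\begin{enumerate}
\item $\Sigma$ is a disc in the normalization of a ruling curve, and $\eta=u^md\zeta$.
\item $\Sigma$ consists of two discs in distinct compact characteristic curves, joined at a node or through a third curve which is a general ruling curve. Here $\eta_1=u^md\zeta_1/\zeta_1$ and $\eta_2=-u^md\zeta_2/\zeta_2$.
\item $\Sigma$ is a double cover $t=\zeta^2$ of a disc in a normalized ruling curve, with a ruling curve $C'$ of another divisor attached at $\zeta=0$. Here $\eta=u^md\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), let $\alpha$ and $\beta$ vary. In (2), let $\beta_1$ and $\beta_2$ vary. By \eqref{dimension}, the family $Z$ lies in a family of dimension $N-1$. After normalization, this has the form $\Delta_u\times Z$ near a general point of $Z$. If $\eta$ vanished on it, each bordered component would lie in a single characteristic curve by Lemma~\ref{order}. Then no node would be smoothed, and the family would be $Z$ itself. So the one parameter left by Stokes' theorem is $u^m$ times a unit, and we absorb the unit into $u$.

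In (3), the branch point can move, so a further argument is needed. Remove a general small disc from $C'$, and use a neighborhood of that disc in $X$ as the second cap. Let $\alpha=\alpha_1$, $\beta=\beta_1$ and $\beta_2$ vary. As before, the locus $\eta=0$ near $Z$ consists of unsmoothed curves. It is the family $\mathcal B$, of dimension $N-1$, of covers $t=\zeta^2-a^2$ with $C'$ attached at $\zeta=a$. By \eqref{dimension}, $\mathcal B$ lies in an irreducible family of dimension $N$. Let $\mathcal M$ be its normalization.

Apply Lemma~\ref{order} at a general point of any divisor of $\mathcal M$ over $\mathcal B$. On the main component,
\[
\theta^0=\Bigl(\alpha^0+\frac{\beta^0}{\zeta-a}\Bigr)d\zeta .
\]
The ruling curve is immersed at $t=-a^2$, so there is a chart $(t,w,x)$ at that point. The form $w\,dt$ vanishes at the ramification point, and hence so does $\theta^0$. Thus $\alpha/\beta$ restricts to $1/a$ on every divisor over $\mathcal B$.

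It follows that $\alpha/\beta$ is not holomorphic at the points over $Z$ of such a divisor. Since $\mathcal M$ is normal, a polar divisor passes through these points, and it does not lie over $\mathcal B$. On this polar divisor, $\beta=\beta_2=0$ and $\alpha\not\equiv0$. Its normalization gives the required family.
\end{proof}

\subsection{Elliptic ends}

Choose four marked points on the ruling curves of $D$. Let $E_x=\C/(\Z+\tau(x)\Z)$ be the double cover branched at these points, with flat coordinate $\zeta$ centered at a ramification point. We call a point of $E_x$ \emph{special} if the family of maps $E_x\to X$ is not an immersion there.

\begin{lemma}\label{end}
There is an $m\geq1$ with the following property. For every $M$ there are $\delta>0$, a smooth map
\[
\Psi\colon\{(\zeta,u):u\neq0,\ |u|^m(1+|\zeta|)<\delta\}\times Z\longrightarrow X,
\]
and an integrable complex structure $J$ making $\Psi$ holomorphic, such that:
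\begin{enumerate}
\item $J-J_\st$ and $\Psi^*\sigma-d\zeta\wedge d(u^m)-\omega$ are $O(|u|^M)$, together with their first $M$ derivatives. Here $\omega$ is a holomorphic form in $(u,x)$.
\item In a chart near a nonspecial point, $\Psi=(\zeta+O(u),\,u^m(1+O(u)),\,x+O(u))$.
\end{enumerate}
Any multiple of $m$ has the same property.
\end{lemma}

\begin{proof}
\emph{Step 1: a neighborhood of the elliptic family.}
Near nonspecial points, substitute $w=u^m$ in the charts. Near special points, use the discs of Lemma~\ref{local}(1) and (3), with a common $m$. Parametrize them by the affine coordinate of the capped curve and by the value of $x$ at $\infty$. By Lemma~\ref{order}, all transition maps have the form
\[
(\zeta+\lambda(x)+O(u),\ u+O(u^2),\ x+O(u^m)),\qquad \lambda\in\Z+\tau\Z.
\]
They define a manifold $\sE$ containing $\sE_0=\bigcup E_x$ as the divisor $u=0$, together with a holomorphic map $\sE\setminus\sE_0\to X$. The pullback of $\sigma$ extends to $\sE$ by Hartogs' theorem.

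\emph{Step 2: a normal form.}
To any finite order along $\sE_0$, the universal cover of $\sE$ has global coordinates, of the above shape, in which the deck group is generated by $\zeta\mapsto\zeta+1$ and a map
\[
G(\zeta,u,x)=(\zeta+\tau(x)+O(u),\ u+O(u^2),\ x+O(u^m))
\]
whose error terms do not depend on $\zeta$.

We prove this by induction on the order. The obstruction lies in $H^1(\sE_0,\mathcal T)$, where $\mathcal T$ is the bundle of admissible vector fields of the next order. This bundle is an extension of trivial bundles. Now $Z$ is Stein, and $H^1(E_x,\sO)$ is generated by the homomorphism $1\mapsto0$, $\tau\mapsto1$. So the obstruction is represented by a group cocycle that vanishes on $1$ and takes a $\zeta$-independent value on $\tau$. Changing $G$ by that value removes it.

In these coordinates, the Taylor coefficients of $\sigma$ in $u$ are entire and periodic in $\zeta$. By $G$-invariance they grow polynomially, so they do not depend on $\zeta$. Thus $\sigma=d\zeta\wedge dW+\omega$ to the given order, with $W=u^m(1+O(u))$ and $W\circ G=W$. Replacing $u$ by $W^{1/m}$ and truncating, we may take $G$ holomorphic with $u\circ G=u$.

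\emph{Step 3: unwrapping.}
A partition of unity gives a diffeomorphism from the quotient of this model to $\sE$, holomorphic to the given order along $u=0$. Since $G$ moves $x$ by $O(u^m)$, the iterates $G^j$ are defined for $|j|\leq\delta'|u|^{-m}$. Their derivatives of fixed order are bounded by fixed powers of $|u|^{-1}$. Every point of the domain in the statement is carried into a fixed compact set by such an iterate and an integer translation. This defines $\Psi$, and $J$ is pulled back from $\sE$. The estimates follow if the order in Step~2 is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rich}]
Fix four marked points for $D$. Let $\zeta_0(x)\in\C$ be a lift of another marked point, at which $D'$ is met. Lemma~\ref{pairs} gives a ruling curve of $D'$ through this point. Choose four marked points on that curve away from the node. We apply Lemma~\ref{end} on both sides and Lemma~\ref{local}(2) at the node, with a common $m$.

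The latter gives a family of annuli with parameters $\beta\neq0$ and $x$. On the side of $D$,
\[
w\cdot(\zeta-\zeta_0(x))=\beta\,(1+o(1))\qquad(\beta\to0),
\]
and the same holds with $-\beta$ on the other side. Pass to the $m$-fold covers of the annuli. Continue them on the side of $D$ by
\[
\Psi\bigl(\zeta_0(x)+s^m,\ \beta^{1/m}/s,\ x\bigr),\qquad |s|^m\geq\rho,
\]
and likewise on the other side.

Let $(\log(\beta/\beta_0),x)$ range over a fixed small polydisc, and let $\beta_0\to0$. For large $M$, the structure $J$ extends across $s=\infty$, which is a complex hypersurface. It converges to the standard structure with as many derivatives as we wish. By the Newlander--Nirenberg theorem with parameters, each cap has holomorphic coordinates converging to the given ones.

We have therefore obtained a manifold from $\P^1\times\Delta^{N-1}$ by regluing two caps along maps that converge to the identity. The spheres persist as a family close to the product family. This follows from the implicit function theorem, since the Laurent splittings on the two gluing annuli have bounds independent of the length of the neck. Deleting the two hypersurfaces at infinity gives a holomorphic map $\C^*\times\Delta^{N-1}\to X$, and hence a strip.

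By Lemma~\ref{end}(1), $\sigma$ has logarithmic poles at infinity, with residues $\pm m\,d\beta$. The curves are therefore tangent to $\Ham_c$, where $c$ assigns to a curve the value of $\beta$ at infinity. So every point with sufficiently small $w\neq0$ near a general point of $D$ lies in the \'etale image of a strip with direction $\Ham_c$. By Cauchy's estimates,
\begin{equation}\label{directions}
d\log c=d\log w+d\log(\zeta-\zeta_0(x))+o(1)
\end{equation}
in the coframe $d\log w,d\zeta,dx$.

The limits in \eqref{directions} span the cotangent space as $\zeta_0$ varies. Indeed, suppose that a vector annihilates all of them. Comparing $\zeta_0$ with $\zeta_0+1$, we see that it annihilates $\log w$ and every $\zeta-\zeta_0$. Comparing with $-\zeta_0$ and $\zeta_0+\tau$, we see that it annihilates $\zeta$, $\tau$ and every $\zeta_0$. The marked curve is then stationary, so the vector is zero by richness.

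Thus a punctured neighborhood of a general point of $D$ is flexible. By Lemma~\ref{disc}, so is the point itself. The excluded points of $D$ lie in countably many locally closed analytic subsets of positive codimension. A general small disc through any point of a resolution of $D$ has its boundary outside these subsets. A second application of Lemma~\ref{disc} finishes the proof.
\end{proof}

\subsection{A rich set of divisors}

\begin{lemma}\label{multiplication}
Let $f\colon X\to B$ be a Lagrangian fibration in the second case of Lemma~\ref{fibration}(3). If the set $\sD$ of uniruled prime divisors dominating $B$ is nonempty, then it is rich, and each member has infinitely many other members meeting its general ruling curve. The same holds on every irreducible symplectic birational model of $X$.
\end{lemma}

\begin{proof}
A multisection of degree $e$ defines rational self-maps $[r]$ of $X$ over $B$ for $r\equiv1\bmod e$. With respect to a suitable local section, they are multiplication by $r$. They preserve $\sD$. The translates of this section by the $t_\mu$ split $TX$ into a horizontal and a vertical part, and $d[r]=(\id,r)$.

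Fix $D\in\sD$, a very general fiber $A=X_b$, and a component $\Theta$ of $D\cap A$. Write $(\theta^h,\theta^v)$ for the conormal of $D$ along $\Theta$. Since $A$ has no elliptic quotient, the Gauss map $[\theta^v]$ is nonconstant.

We claim that the $\theta^h$ span $T_b^*B$. Suppose that they annihilate $\xi$. The $\bar\partial$-derivative of the horizontal lift of $\xi$ is the constant Kodaira--Spencer form $\kappa$. Differentiating along $\Theta$ gives $\theta^v(\kappa\bar v)=0$ for all $v\in\ker\theta^v$. If $\theta^v\kappa$ were nonzero, it would be proportional to $\overline{\theta^v}$, and the Gauss map would be antiholomorphic, hence constant. So $\kappa$ vanishes on the quotient of $A$ by the stabilizer of $\Theta$. As $A$ is isotypic, $\kappa=0$, and therefore $\xi=0$.

Since $\Theta$ lies in no translate of a proper real subtorus, the images under $[r]$ of any open piece of $\Theta$ equidistribute in $A$, by Weyl's criterion. Locally, these images approach hyperplanes. Given general points $p\in D\cap A$ and $a\in\Theta$, there are thus $a_r\to a$ in $\Theta$ with $p_r=[r]a_r\in D$ and $p_r\to p$. At $p_r$, the divisor $[r]D$ has a branch with conormal
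\[
(r\theta^h(a_r),\ \theta^v(a_r)).
\]
The ruling of $D$ is not vertical at $p$. By the claim, this branch is transversal to the ruling for large $r$, so it gives a marked point. Equidistribution shows that infinitely many distinct divisors occur.

Suppose that richness fails for $D$. Then the parametrized ruling curves have a nonzero infinitesimal deformation that fixes the parameters of all marked points. This gives a nonzero holomorphic vector field $\xi$ on an open subset of $D$, tangent to all the above branches. Hence
\[
r\,\theta^h(a_r)(\xi^h(p_r))+\theta^v(a_r)(\xi^v(p_r))=0.
\]
Letting $r\to\infty$ and using the claim, we get $\xi^h\equiv0$. Then $\xi^v(p)$ is annihilated by all conormals of the ample divisor $D\cap A$, so $\xi=0$. This is a contradiction. Only points near general points of $D$ were used, so the conclusion is birationally invariant.
\end{proof}

\section{Steering cylinders}\label{steering}

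Let $X_0$ be a projective irreducible symplectic manifold of Picard rank three. Suppose that it has two symplectic automorphisms acting on $\Pic(X_0)$ as nontrivial Eichler transvections, with nonproportional nef isotropic fixed classes $\ell,\ell'$. They generate a group $\Gamma$ that fixes no nonzero class in $\Pic(X_0)$.

Let $f\colon X_0\to B$ be the fibration defined by $\ell$. Let $\sD$ be the $\Gamma$-orbit of a uniruled divisor given by Lemma~\ref{fibration}(1). That divisor and its ruling curves have classes proportional to $\ell$. Indeed, any other class in $\ell^\perp$ acquires negative degree under some power of the transvection.

Let $\F$ be $\R$ or $\C$. Choose pairwise nonproportional, hence independent, classes $\ell_1,\ell_2,\ell_3\in\Gamma\ell$. Choose $\kappa\in\Pic(X_0)\otimes\F$ such that the numbers $q(\kappa,\ell_i)$ generate $\F$ as a convex cone. Iterating a transvection that fixes $\ell_i$ shows:
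\begin{equation}\label{large}
\begin{gathered}
\text{members of $\sD$ have ruling curves $C'$ with $|\kappa\cdot C'|$ arbitrarily large}\\
\text{and with argument arbitrarily close to that of $q(\kappa,\ell_i)$.}
\end{gathered}
\end{equation}
Let $(X_s,\sigma_s)$ be the universal deformation of $(X_0,\sigma_0)$, trivialized smoothly. Define $s(\eps)$ by the period
\[
[\sigma_{s(\eps)}]=\sqrt{1-\eps^2q(\kappa)/q(\Re\sigma_0)}\;[\Re\sigma_0]+i[\Im\sigma_0]+\eps\kappa .
\]
Let $S_\C$ be the whole base, and let $S_\R$ be the locus $[\Im\sigma_s]=[\Im\sigma_0]$.

\begin{proposition}\label{tube}
There is a nonempty open set $V\subset B^\circ$ with the following property. For all small $\eps>0$ and all $s\in S_\F$ sufficiently close to $s(\eps)$, every point of $f^{-1}(V)$ is flexible in $X_s$. The same holds for each $\Gamma$-translate of $f$.
\end{proposition}

All lemmas below apply equally to the translates of $f$.

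\subsection{Horns}

Put $d=3N-1$, $k=3d$ and $\langle\zeta\rangle=\max(1,|\zeta|)$. A \emph{horn} is a holomorphic map from
\[
\{(\zeta,y)\in\C\times\C^{N-1}:|y|<\delta\langle\zeta\rangle^{-1/d}\},
\]
for some $\delta>0$, which is \'etale along the axis $y=0$.

Let $F_1,F_2$ be \'etale germs with $F_1(0)=F_2(0)$. Let $v(z)\in\C^N$ be the value of $(F_1^{-1}F_2)_*\partial_\zeta$ at $(z,0)$. The germs \emph{cross well} if the $3N$ functions $z^iv_j(z)$, $0\leq i\leq2$, are linearly independent modulo $z^{d+1}$. This is an open condition on $(d+1)$-jets.

\begin{lemma}\label{crossing}
If two horns $F_1,F_2$ cross well, then $F_1(z_0,0)$ is flexible for every $z_0\neq0$.
\end{lemma}

\begin{proof}
Work with absolutely convergent Laurent series on a small circle $|z|=\rho<|z_0|$. We seek a small $\C^N$-valued series $\xi$, with only negative powers, such that
\[
(t,y)=F_2^{-1}F_1\bigl((z,0)+\xi\bigr)
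\]
has $t=O(z^{-d})$ and $y=O(z)$. For such $\xi$, the maps $F_1((z,0)+\xi)$ on $|z|\geq\rho$ and $F_2(t,y)$ on $0<|z|\leq\rho$ are defined, by the shape of a horn. Together they give a holomorphic map from $\C^*$.

The series $\xi=0$ is a solution. The linearized equation is the \v Cech complex of a vector bundle $\mathcal N$ on $\P^1$. Its local sections vanish at $\infty$ and lie in $z^{-d}\sO v+z\sO^N$ at $0$. Crossing well means that the coefficients of $z^0,z^{-1},z^{-2}$ in $tv$ take arbitrary values as $t$ ranges over $z^{-d}\sO$. This says that $H^1(\mathcal N(-2))=0$.

So the solutions form a manifold, and evaluation of one-jets at $z_0$ is a submersion. We obtain strips that are \'etale at $F_1(z_0,0)$ and have an open set of directions there.
\end{proof}

\begin{lemma}\label{jets}
Let $F_m$, $m\in\Z$, be holomorphic maps on $\{m-\delta<\Im\zeta<m+1+\delta,\ |y|<\delta\}$. Suppose that $F_m=F_{m+1}\circ(\id+E_m)$ near the axis, where the $E_m$ are holomorphic and uniformly bounded on the overlaps, and are $O(|y|^{k+1})$. Then there is a horn with the same $k$-jets along the axis.
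\end{lemma}

\begin{proof}
Suppose that $|e_m(\zeta)|\leq\langle\zeta\rangle^{a-3}$ on the overlaps, with $a\geq0$. Then the Cousin problem $\xi_{m+1}-\xi_m=e_m$ has a linear solution with $|\xi_m|\leq C\langle\zeta\rangle^a$, where $C$ does not depend on $a$. To see this, use a partition of unity and the Cauchy kernel, multiplied by $(\zeta/\zeta')^{\lfloor a\rfloor}$ where $|\zeta'|>1$.

Apply this coefficientwise to series in $y$, with the norms
\[
\Bigl\|\sum f_\gamma y^\gamma\Bigr\|_a=\sum r^{|\gamma|}\sup|f_\gamma|\langle\zeta\rangle^{a-|\gamma|/d}.
\]
They satisfy $\|fg\|_{a+b}\leq\|f\|_a\|g\|_b$. Consider the series $\xi=O(|y|^{k+1})$ with $\|\xi\|_{1/d}\leq r$. On this set, $E_m\circ(\id+\xi_m)$ has size $O(r^{k+1})$ and Lipschitz constant $O(r^k)$ in the norm $\|\cdot\|_{3+1/d}$. For small $r$, the equation $\xi_{m+1}-\xi_m=E_m\circ(\id+\xi_m)$ is therefore solved by contraction, on slightly narrower bands. The maps $F_m\circ(\id+\xi_m)$ form the horn.
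\end{proof}

\subsection{Jets of uniruled divisors}

\begin{lemma}\label{zariski}
Let $R_j\to X_0$ be the bundle of $j$-jets of symplectic charts. A $\Gamma$-invariant closed subvariety of $R_j$ that dominates $X_0$ equals $R_j$.
\end{lemma}

\begin{proof}
The structure group is $G_j=\Sp_N\ltimes U_j$. The Lie algebra of $U_j$ consists of the Hamiltonians of degrees $3,\dots,j+1$, and it is generated by the cubic ones.

We first show that $\sO(R_j)=\C$. For $j=1$, this follows from the Bochner principle, since the holonomy is $\Sp(n)$. If it fails for some $j$, then $(\sO(R_j)/\C)^{U_j}$ is nonzero. This space embeds in $\operatorname{Hom}(U_j,\C)$, the irreducible dual of the space of cubics. An $\Sp_N$-equivariant lift defines a section of $R_2/\Sp_N$, that is, a holomorphic connection on $TX_0$. This contradicts $c_2(X_0)\neq0$.

Now intersect the ideal of the dominant components with the bundle associated to a finite-dimensional $G_j$-submodule $W\subset\sO(G_j)$. We obtain a saturated $\Gamma$-invariant subsheaf of some rank $r$. Its determinant is $\Gamma$-invariant, hence trivial. It thus defines an equivariant map $R_j\to\bigwedge^rW$, which must be constant. So the corresponding space of functions on $G_j$ is translation invariant. As these functions have a common zero, $r=0$.
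\end{proof}

The same conclusion holds for jets of smooth hypersurfaces, and for jets of submersive functions modulo constants, because $G_j$ acts transitively on both.

Let $\mathcal P$ be the space of polynomial maps $y\mapsto\C^N$ of degree at most $k$. Let $\mathfrak g_\F\subset\mathcal P$ be the real subspace of jets of the fields $\Ham_{c\zeta+H(y)}$ with $c\in\F$. At a transversal intersection $p$ of the axis of a flow box with a member of $\sD$, write the branch as $h_p=\zeta-\zeta_p(y)=0$.

\begin{lemma}\label{span}
\leavevmode
\begin{enumerate}
\item Let $\R\mu$ be dense in $H_1(A,\R/\Z)$. Over a dense open subset of the base, the jets of the $\Ham_{h_p}$ along any orbit of $\Ham_{w_\mu}$ span $\mathfrak g_\R$ over $\R$.
\item For some $g\in\Gamma$, there are actions of $f$ and $f\circ g$ whose flow boxes cross well at some point.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{zariski}, the jets of members of $\sD$ are Zariski dense. Jets of divisors not dominating $B$ lie in a proper subvariety. Hence density also holds over a very general fiber $A$.

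On $A$, consider the holomorphic bundle of $j$-jets of functions $c\zeta+H(y)$, $c\in\C$, modulo constants. The $h_p$ along the orbit of a point span a complex subspace of its fiber. The dimension of this subspace is lower semicontinuous and flow invariant. All orbits are dense, so it is constant. These subspaces thus form a holomorphic, hence algebraic, subbundle. By Zariski density, it is the whole bundle. So over $A$, the $\zeta_p$ along an orbit satisfy no complex linear relation on jets of positive order.

The locus where the real span is full is open and flow invariant, hence a union of fibers. Suppose that it is not dense. Near a point where the real span has locally maximal dimension, there is then a relation
\[
\Re\bigl(\mathcal L(y,\bar y)\zeta_p(y)\bigr)=r(y,\bar y)\quad\text{for all }p.
\]
Here $\mathcal L\neq0$ is a differential operator without constant term, and the coefficients are real analytic. Center the coordinates over a very general fiber, and set $\bar y=0$. We find that all $\mathcal L(y,0)\zeta_p$ lie in one finite-dimensional space of germs. The image of $\mathcal L(y,0)$ is infinite-dimensional, so this yields a complex linear relation on some finite jet. That is a contradiction.

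(2) Fix an action of $f$ at a very general point. Crossing well is a Zariski open condition on the jet of the second Hamiltonian. It is nonempty, as the choice $v_j=z^{3(j-1)}$ shows. The jets of complex linear combinations of actions form a constructible set, because the Gauss--Manin connection is algebraic. By Lemma~\ref{zariski}, its $\Gamma$-translates are dense over our point. Finally, real actions are Zariski dense among the complex combinations.
\end{proof}

\subsection{Attaching rational curves}

Let $D,D'\in\sD$ have nonproportional classes. Then $D'$ meets the general ruling curve $C$ of $D$. Let $C\cup C'$ be as in Lemma~\ref{pairs}, and put $c=\kappa\cdot(C+C')$. Assume that $c\neq0$.

\begin{lemma}\label{tooth}
There is an open subset of full measure in $D$ whose points $p$ have the following property. Let $h$ be a local equation of $D$, and let $\psi_\eps$ be a holomorphic family of symplectic charts of $X_{s(\eps)}$ at $p$. Then there are holomorphic maps $\Phi_\eps$, $\eps\neq0$, from a fixed neighborhood of $p$ to $X_{s(\eps)}$, with
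\[
\Phi_\eps=\psi_\eps\circ\Bigl(\id\pm\frac{\eps c}{2\pi i}\Ham_{\log h}+o(\eps)\Bigr)
\]
locally uniformly off $D$. The images of a transversal disc under $\Phi_\eps$ and $\psi_\eps$ differ by the class of $C+C'$.
\end{lemma}

The sign depends only on conventions, and we omit it from now on. The property does not depend on the choice of $h$ or $\psi_\eps$. We call such a point $p$ \emph{valid} for $D'$.

\begin{proof}
In $X_0$, the general $C\cup C'$ deforms only within the family of Lemma~\ref{pairs}. Indeed, its smoothings would sweep out an irreducible proper subvariety containing both $D$ and $D'$.

Choose Darboux coordinates $(\zeta,y)$ with $h=\zeta$. Use $\psi_\eps$ to cap off the discs $y=\mathrm{const}$ to spheres with trivial normal bundle. Consider the stable maps to the resulting total space, of dimension $N+1$, near the union of a sphere and $C\cup C'$. Their space $\mathcal M$ has dimension at least $N$. It maps to $\C^N$ by $\eps$ and the value of $y$ at infinity.

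Let $\tau$ be the smoothing parameter of the node on the sphere. In a suitable affine coordinate $z$, Laurent expansion gives the map near that node as
\[
(z+z_0,\,y)+G(\tau/z),\qquad G(t)=G_1t+G_2t^2+\cdots,
\]
where $G$ is close to the germ of $C$. In particular, $\sigma_\st(\partial_\zeta,G_1)\neq0$. Since $\sigma_{s(\eps)}$ vanishes on the curve, Stokes' theorem gives
\[
2\pi i\,\tau\,\sigma_\st(\partial_\zeta,G_1)=\pm\eps c .
\]
Thus $\eps=0$ forces $\tau=0$. By the first paragraph, $\mathcal M\to\C^N$ is finite, hence locally onto. Near a general point of $\eps=0$, it has a section after extracting a root of $\eps$. Along this section, $z_0\to0$, and $G_1$ tends to a multiple of $\Ham_\zeta$. The two displayed formulas now give the assertion.
\end{proof}

Choose $\mu$ as in Lemma~\ref{span}(1). Call $b\in B^\circ$ \emph{good} if the conclusion of that lemma holds at $b$, and if, for all pairs $D,D'$ as above, almost every point of $D\cap f^{-1}(b)$ is valid. Good points are dense by Fubini's theorem. Fix one. After rescaling $\mu$, we may assume that $\Z\mu$ is dense and that a spanning set of intersection points lies in a disc of radius $1/10$ on an orbit.

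We use actions $w=w_{\lambda/L}$, where $\lambda$ is integral, $L$ is large and $\lambda/L$ is close to $\mu$. Their flow boxes have period $L$ in $\zeta$. Choose flow boxes $\psi$ depending smoothly on $w$ and on a base point $b'$ near $b$. Every point over $b'$ is the \emph{center} $t_\theta\psi(0)$ for a unique $\theta$. Choose $\nu$ with $dw_\nu=i\,dw$ at $b'$, and put $\psi_m=t_{\theta+m\nu}\psi$. Then
\[
\psi_m(\zeta+i,y)=\psi_{m+1}(T(\zeta,y)),
\]
where $T$ is the time-one map of $iw-w_\nu$. The map $T$ fixes the axis, preserves $w$ and $\partial_\zeta$, and has unipotent linear part. Let $U=T_*$ act on $\mathcal P$. Fix $K\geq3\|U^{\pm1}\|$, independently of $L$ and of the center.

The \emph{mean} $\bar Y\in\mathcal P$ of an $L$-periodic holomorphic field $Y$ is the $k$-jet of its average over $\Re\zeta$. Fix an $L$-periodic primitive $\vartheta$ of $\sigma_\st$. The \emph{flux} of a periodic symplectic map $\gamma$ is the period of $\gamma^*\vartheta-\vartheta$.

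\begin{lemma}\label{charts}
Fix $w$ as above. For small $\eps>0$, for $s\in S_\F$ sufficiently close to $s(\eps)$, for every center near $f^{-1}(b)$ and every $m\in\Z$, there is a finite set of symplectic maps
\[
\phi_m\colon\{-1<\Im\zeta<2\}/L\Z\times\Delta^{N-1}\longrightarrow X_s
\]
with the following properties, uniformly in all choices.
\begin{enumerate}
\item Near $\Im\zeta=0$ and $\Im\zeta=1$, we have $\phi_m\to\psi_m$ as $\eps\to0$.
\item Near $\Im\zeta=0$, we have $\phi_m(\zeta+i,y)=\phi_{m+1}(\gamma_m(\zeta,y))$. Here $\gamma_m=T\circ(\id+\eps Y_m+o(\eps))$ has flux in $\F$, and $Y_m$ is bounded.
\item The mean $\bar Y_m\in\mathfrak g_\F$ depends only on the choice of $\phi_m$. Its possible values come within distance $1$ of every point of $\mathfrak g_\F$ of norm at most $2K^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: reference charts.}
The domain is Stein and has $H^2=0$. So $\psi_m$ deforms to symplectic maps $\psi_{m,s}$ into $X_s$, by Moser's argument. Finitely many families of such deformations suffice, by compactness.

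Write $\psi_{m,s(\eps)}=\psi_m+\eps Q+o(\eps)$ in the smooth trivialization. Then $d(\iota_Q\sigma_\st)=-\psi_m^*\dot\sigma$. The average of this equation over $\Re\zeta$ does not involve $L$, and its right side is bounded in every $C^r$-norm independently of $L$. Its solutions differ by $\zeta$-independent holomorphic symplectic fields. After composing with the flow of such a field, we may assume that the average of $Q$ is bounded independently of $L$.

If $\F=\R$, write $\Im\sigma_s=\Im\sigma_0+d\alpha_s$, with $\alpha_s$ smooth in $s$ and $\alpha_0=0$. The form $\sigma_0$ is exact near $f^{-1}(b)$, so we obtain a primitive of $\Im\sigma_s$ there. Shift $w$ by $O(\eps)$ in each chart, so that the period of this primitive on the core circle keeps its value at $s=0$. All fluxes are then real. In either case, the means of the transitions between reference charts are bounded by a constant $K_0$ independent of $L$.

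\emph{Step 2: modifications.}
Take valid transversal intersection points $p$ in disjoint discs in $1/4<\Im\zeta<3/4$, with constants $c_p$ as in Lemma~\ref{tooth}. Put
\[
H=\sum_p\frac{c_p}{2\pi i}\log\bigl(1-e^{-2\pi ih_p/L}\bigr).
\]
Off smaller discs, use $\psi_{m,s}\circ(\id+\eps\Ham_H)$. On each disc, use $\Phi_\eps$ composed with the time-$\eps$ flow of the regular part of $H$. The discrepancy is $o(\eps)$, also after deforming $\Phi_\eps$ to $X_s$. So these maps glue with corrections $o(\eps)$.

By the maximum principle, the pullback of $\sigma_s$ is $\sigma_\st+o(\eps)$ everywhere, and Moser's argument makes it $\sigma_\st$. If $\F=\R$, the attached curves have period zero for $\Im\sigma_s$. A shift of size $o(\eps)$ therefore restores the normalization of Step~1 at both boundary circles.

The mean of $\Ham_H$ is zero below the discs and $-L^{-1}\sum c_p\Ham_{h_p}$ above them. The latter is the contribution to $\bar Y_m$.

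\emph{Step 3: the possible means.}
There is an open set $O$ of phases $\theta$ for which $t_\theta\psi$ meets divisors $D_1,\dots,D_r$ near $\zeta=i/2$, with the $\Ham_{h_j}$ close to a fixed basis of $\mathfrak g_\R$. By \eqref{large}, choose divisors $D'_{ij}$ whose constants $c_{ij}$ are very large and have nearly the arguments of $q(\kappa,\ell_i)$.

Since $b$ is good, there are disjoint open sets $O_{ij}\subset O$, each of measure greater than $\varrho=\operatorname{vol}(O)/6r$, on whose closures the $j$th point is valid for $D'_{ij}$. Note that $\varrho$ does not depend on the $D'_{ij}$. By unique ergodicity, if $\lambda/L$ is close to $\mu$ and $L$ is large, then each chart has at least $\varrho L$ integer translates in one period with phase in $O_{ij}$. At each of them, we may perform the modification or omit it.

The convex hull of the resulting contributions contains a ball about $0$ of radius comparable to $\varrho\min|c_{ij}|$, as one checks on linear functionals. We choose the $c_{ij}$ so that this radius exceeds $K_0+2K^2$. Each point of the hull is a sum of the available terms with coefficients in $[0,1]$, of which at most $\dim\mathfrak g_\F$ are fractional. Rounding these changes the sum by $O(1/L)$. This proves (3).
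\end{proof}

\subsection{Choosing the charts}

The powers of $T$ are usually unbounded. We first correct this. Let $\mathcal G$ be the group of $k$-jets of symplectic maps that fix $0$ and preserve $w$ and $\partial_\zeta$.

\begin{lemma}\label{semigroup}
The identity is a product of elements of any given neighborhood of $T$ in $\mathcal G$.
\end{lemma}

\begin{proof}
The Lie algebra of $\mathcal G$ consists of the Hamiltonians $H(w,x)$ of degrees $2,\dots,k+1$. It is perfect: polynomials of positive degree in $x$ are sums of brackets with quadratic ones, and $w^j=\{w^{j-1}x_1,wx_2\}$ for conjugate coordinates $x_1,x_2$. Thus $\mathcal G=\Sp_{N-2}\ltimes R$ is perfect, with $R$ unipotent.

We show, by induction on $\dim R$, that an open subsemigroup $S$ containing a unipotent element contains $1$, and so is the whole group. If $R=1$, multiply the unipotent element by a regular element of finite order, close to $1$, in the same Borel subgroup. The product has finite order.

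Otherwise, let $W$ be an irreducible submodule of the center of $R$. By induction, $S$ surjects onto $\mathcal G/W$. If $1\notin S$, then the nonempty open semigroup $S\cap W$ lies in a real half-space $\chi\geq0$. Its closed convex cone is invariant under conjugation, as the products $sv^js'$ with $ss'\in W$ show. If $W$ is a nontrivial module, averaging $\chi$ over a maximal compact subgroup gives a contradiction.

If $W$ is trivial, then $W\subset[R,R]$. For $v\in W$, the power $v^j$ is then a product of $o(j)$ elements of a fixed compact set. Lifting these factors to $S$ modulo $W$ gives $v^jv'\in S$, with $v'\in W$ and $|v'|=o(j)$. This is impossible when $\chi(v)<0$.
\end{proof}

\begin{lemma}\label{horns}
In the situation of Lemma~\ref{charts}, every point of $X_s$ over a fixed neighborhood of $b$ is the origin of a horn. As $\eps\to0$, the $k$-jet of this horn along $\R\times\{0\}$ converges uniformly to that of the flow box with this center.
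\end{lemma}

\begin{proof}
\emph{Step 1: the equation.}
By Lemma~\ref{semigroup}, choose a periodic sequence $g_m=T+O(\eps^2)$ in $\mathcal G$ such that the sequence defined by $P_0=\id$, $P_{m+1}=g_mP_m$ is periodic. We seek charts $\phi_m$ and maps $h_m=\id+\eps\xi_m$ on $0\leq\Im\zeta\leq1$. The $\xi_m$ are to be uniformly bounded, $L$-periodic and polynomial in $y$, and to satisfy
\begin{equation}\label{sewing}
\gamma_m\bigl((\zeta,y)+\eps\xi_m(\zeta+i,y)\bigr)\equiv h_{m+1}(g_m(\zeta,y))\pmod{y^{k+1}}
\end{equation}
on $\Im\zeta=0$. This equation continues the $h_m$ to wider bands. Lemma~\ref{jets} then applies to the maps $\phi_mh_mP_m(\zeta-im,y)$ and gives the horn.

Split $\xi_m=\xi_m^++a_m+\xi_m^-$ into positive, zero and negative Fourier modes. As unknowns, take $a_m\in\mathcal P$ and the absolutely convergent Fourier series $\xi_{m+1}^+\circ g_m$ and $\xi_m^-(\cdot+i)$ on $\Im\zeta=0$. With this choice, every remaining substitution of $g_m^{\pm1}$ takes place at distance $1$ from the boundary of the domain, so no derivatives are lost. Equation \eqref{sewing} is a perturbation of the linear system
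\[
\xi_{m+1}=T_*\bigl(\xi_m(\cdot+i)+Y_m\bigr).
\]
The remainder involves only neighboring indices. On bounded sets, it and its Lipschitz constant are $o(1)$.

We add two conditions at $m=0$. First, we prescribe $\xi_0(0,0)$. Second, we require the average $\omega_0$ of $h_0^*\sigma_\st$ over $\Re\zeta$ to equal $\sigma_\st$ modulo $y^k$. This has the form $\mathcal L_{a_0}\sigma_\st=O(\eps)$, with a closed right side. We impose it by defining $a_0-a_0(0)$ through a fixed right inverse of $a\mapsto\mathcal L_a\sigma_\st$.

\emph{Step 2: solving for arbitrary choices.}
Cut off the remainders by retracting each unknown radially onto a large ball. In the linear system, the positive modes propagate upwards and the negative modes downwards, with spectral radius $e^{-2\pi/L}$. The zero modes obey
\[
a_{m+1}=U(a_m+\bar Y_m),
\]
and $U$ is unipotent. Fix $0<\chi<2\pi/L$. The linear system is invertible for the weighted norm $\sup e^{-\chi|m|}|\cdot|$. So for any choice of charts, the cut-off system has a unique solution in this norm. Its nonzero modes are bounded independently of $m$ and of the choices. We take the ball so large that the cutoff is inactive wherever $|a_m|\leq K$.

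Suppose that two choices of charts agree for $-M\leq m<M$. Then the solutions differ by $O(e^{-\chi M})$ in the weighted norm. Inserting this in the recursion for the zero modes gives
\begin{equation}\label{sensitivity}
|a_m-a'_m|\leq CM^Ce^{-\chi M}+o(1)\qquad(|m|\leq M),
\end{equation}
with $o(1)$ uniform in $M$. Fix $M_0$ so that the first term is less than $1/20$ for all $M\geq M_0$.

\emph{Step 3: conservation laws.}
Suppose that $|a_m|\leq K$ for $|m|\leq M$, so that \eqref{sewing} holds in this range. The $\gamma_m$ are symplectic, so the averages $\omega_m$ of $h_m^*\sigma_\st$ satisfy $\omega_m\equiv g_m^*\omega_{m+1}$. Hence they all equal $\sigma_\st$ modulo $y^k$, and $a_m$ lies within $O(\eps)$ of $\mathfrak g_\C$.

The periods of $h_m^*\vartheta$ on the axis differ by sums of fluxes, which lie in $\F$. Up to sign, a fixed constant and $O(\eps^2)$, these periods are $\eps L$ times the $w$-components of the $a_m(0)$. Consequently,
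\begin{equation}\label{conserved}
\operatorname{dist}(a_m,\mathfrak g_\F)\leq|a_0|+O(\eps)\qquad(|m|\leq M),
\end{equation}
uniformly in $M$.

\emph{Step 4: the choices.}
First take the prescribed point as center, and consider the linear system with $a_0=0$. By Lemma~\ref{charts}(3), we can choose the charts for $-M_0\leq m<M_0$ successively so that $|a_m|\leq K/3$. Let $e$ be the resulting value of $\xi_0(0,0)$, computed with $Y_m=0$ outside this range.

Move the center by $O(\eps)$ so that the prescribed point has coordinates $\eps e+o(\eps)$ in $\phi_0$. For the finitely many charts already chosen, do this by precomposing with the corresponding changes of flow box. Their $Y_m$ are then unchanged. Now prescribe $\xi_0(0,0)$ so that the horn starts exactly at the given point. The estimate of Step~2 gives $|a_0|\leq1/10$ and $|a_m|\leq K$ for $|m|\leq M_0$, whatever the later choices are.

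Suppose that the charts for $-M\leq m<M$ have been chosen, and that $|a_m|\leq K$ for $|m|\leq M$ for every continuation. Compute $a_{\pm M}$ for one continuation. By \eqref{conserved}, we can choose $\phi_M$ and $\phi_{-M-1}$ with
\[
|a_M+\bar Y_M|<\tfrac54,\qquad |U^{-1}a_{-M}-\bar Y_{-M-1}|<1+\tfrac K{10}.
\]
By \eqref{sensitivity}, $|a_{\pm(M+1)}|\leq K$ for every further continuation. Induction gives a sequence of charts for which the cutoff is never active. This solves \eqref{sewing}. The convergence of the jets follows from $P_0=\id$ and Lemma~\ref{charts}(1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tube}]
Choose a point and two actions as in Lemma~\ref{span}(2). Since the condition is open, we may assume that both actions have dense real orbits and that both base points are good. By Lemma~\ref{horns}, there are horns for the second action through all points of a neighborhood $W$ of the chosen point. Shrink $W$ so that the flow boxes cross well on its closure.

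For the first action, choose $\lambda/L$ so close to $\mu$ that every real orbit over a neighborhood $V$ of $b$ meets a fixed smaller open subset of $W$. For small $\eps$, the horn through any point of $f^{-1}(V)$ then passes through $W$ at some real parameter $\zeta\neq0$. There it crosses a second horn well. Lemma~\ref{crossing} shows that its origin is flexible.
\end{proof}

\section{The Oka property of irreducible symplectic manifolds}\label{proofs}

As in \cite[Definition~5.1]{KL}, let $\rrk(X)\in\{0,1,2\}$ be the dimension of the space of rational classes in $H^{2,0}(X)\oplus H^{0,2}(X)$. It equals $2$ exactly when the Picard rank is maximal. The numerical hypothesis below is that of \cite[Theorem~5.3(2)]{KL}.

\begin{theorem}\label{main}
An irreducible symplectic manifold $X$ with $b_2(X)\geq5+\rrk(X)$ is Oka.
\end{theorem}

For maximal Picard rank, this will follow from the next result, our counterpart of \cite[Theorem~5.4]{KL}.

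\begin{theorem}\label{isotropic}
Let $X$ be a projective irreducible symplectic manifold with $b_2(X)\geq5$. If $\Pic(X)$ contains a nonzero isotropic class, then $X$ is Oka.
\end{theorem}

\begin{proof}
The closed movable cone is cut out of the closed positive cone by the prime exceptional divisors. Reflections in these move an isotropic class to a class $\ell$ in that cone \cite[Section~6]{Mar}. By the SYZ theorem and \cite[Lemmas~2.14 and~2.24]{KL}, $\ell$ defines a Lagrangian fibration $f\colon X'\to B$ on a birational model. This model is smooth by \cite{Nam}, and it is isomorphic to $X$ in codimension one.

Some uniruled prime divisor $D$ dominates $B$. This is clear if a prime exceptional divisor does. Otherwise, all prime exceptional divisors are orthogonal to $\ell$. For an ample class $h$, the isotropic class $\ell'$ of the form $h-t\ell$ then also lies in the closed movable cone. Lemma~\ref{fibration}(1) gives a uniruled divisor $D$ with $q(D,\ell')=0$. Since $q(D,h)>0$, we have $q(D,\ell)>0$, as required.

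\emph{Case 1: the very general fiber is not isogenous to a product of elliptic curves.}
By Lemma~\ref{multiplication} and Proposition~\ref{rich}, all points of $D$ are flexible in $X$. The same holds for infinitely many further prime divisors $D_j$, with $q(D,D_j)>0$ by Lemma~\ref{pairs}. A linear relation among the $D_j$ gives an effective combination $E\neq0$ of them with $q(E)\geq0$. For large $j$, the divisor $D^+=D+jE$ has positive square, so it is big.

Write a multiple of $D^+$ as the sum of a very ample divisor and an effective divisor $E'$. This gives a plurisubharmonic function on $X\setminus D^+$ that is $-\infty$ on $E'$, and smooth and strictly plurisubharmonic elsewhere. The nonflexible points form a compact subset of $X\setminus D^+$.

If this set is not contained in $E'$, consider a point of it where the function is maximal. The Levi polynomial provides a small disc through this point with flexible boundary, contradicting Lemma~\ref{disc}. So the set lies in $E'$, and Theorem~\ref{LAP} applies.

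\emph{Case 2: the very general fiber is isogenous to a product of elliptic curves.}
Over a finite cover of an open subset of $B$, there are $n$ elliptic subschemes that span the fibers. Their translates are orbits of actions. Let $X^\circ\subset X'$ be a dense Zariski open set such that all these curves and their conjugates through its points avoid the indeterminacy locus of $X'\dashrightarrow X$. The flow boxes are then strips in $X$.

For $x\in X^\circ$, the space $V_x$, computed in $X$, thus contains $\ker df$. By Lemma~\ref{transport}(2), $df(V_x)$ is locally constant along the fibers of $X^\circ$. These fibers are connected, so it is constant on each of them.

Take a general ruling curve $C$ of $D$. At two of its points, choose such flow boxes with $w=0$ transversal to $C$. Apply Lemma~\ref{local}(2) to $C$ with the two discs attached. On each cap, $w$ and $x$ extend as small bounded functions, so the cap minus $\infty$ lies in the flow box. We obtain a family of maps $\C^*\to X$.

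By Lemma~\ref{order}, this family is \'etale onto a punctured neighborhood of a general point of $D$, and its direction tends to that of the ruling. Under $\sigma$, the projection of the ruling to $T_bB$ corresponds to the conormal of $D\cap X'_b$. These conormals span, since $D\cap X'_b$ is ample. Hence $df(V_x)=T_bB$ for all $b$ outside countably many locally closed analytic subsets of positive codimension. Theorem~\ref{LAP} applies again.
\end{proof}

Now assume that $\rrk(X)\leq1$ and $b_2(X)\geq5+\rrk(X)$. Fix a marking of $X$ by a lattice $\Lambda$, and work in its component of the marked moduli space. If $\rrk(X)=0$, put $\F=\C$ and $\Lambda'=\Lambda$. If $\rrk(X)=1$, scale $\sigma$ so that $[\Im\sigma]$ is rational, and put $\F=\R$ and $\Lambda'=[\Im\sigma]^\perp$. In both cases, $\Lambda'$ has rank at least five, and both indices of inertia are at least two.

We use the global Torelli theorem \cite{Mar} and the fact that the monodromy group has finite index in $\mathrm O(\Lambda)$. We also use two results of Amerik--Verbitsky. The K\"ahler cones of the marked manifolds with a given period are the chambers cut out by the MBM classes of type $(1,1)$ \cite[Theorem~6.2]{AV15}. Primitive MBM classes $\delta$ satisfy $-M\leq q(\delta)<0$ for some constant $M$ \cite[Theorem~3.17]{AV20}. The next construction is in the spirit of \cite{AV17}.

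\begin{lemma}\label{model}
There is a marked manifold $X_0$ as in Section~\ref{steering}, with $[\Im\sigma_0]=[\Im\sigma]$ if $\F=\R$.
\end{lemma}

\begin{proof}
Choose an odd prime $p>M$ that does not divide the discriminant of $\Lambda'$. Then $\Lambda'/p\Lambda'$ contains a totally isotropic plane. By Meyer's theorem, Hensel's lemma and weak approximation on quadrics, there are isotropic $\ell,\ell'\in\Lambda'$ that reduce to a basis of this plane and satisfy $q(\ell,\ell')>0$. All values of $q$ on the saturation $S_2$ of their span are divisible by $p$.

The complement $S_2^\perp\subset\Lambda'$ is indefinite. Choose a primitive vector $v$ in its dual lattice with $q(v)<-M$, and let $S_3=\Lambda'\cap(\Q S_2+\Q v)$. Suppose that a primitive MBM class $\delta\in S_3$ has $q(\delta,\ell)q(\delta,\ell')\leq0$. Then its component in $\Q S_2$ has nonpositive square. Its other component is an integer multiple of $v$, and so must vanish. But then $p$ divides $q(\delta)$, which is impossible.

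Choose a very general period orthogonal to $S_3$, with the required imaginary part. Its Picard lattice is $S_3$. After a common change of sign, the open cone between $\ell$ and $\ell'$ lies in one chamber. Let $X_0$ be the corresponding manifold.

No wall passes through $\ell$, so no wall meets the horoball $\{q(x)=1,\ q(x,\ell)<M^{-1/2}\}$. A power of the Eichler transvection defined by $\ell$ and $v$ is a monodromy operator. It fixes the period and preserves this horoball, so it is induced by a symplectic automorphism. The same applies to $\ell'$.
\end{proof}

We need the following form of Verbitsky's theorem \cite[Sections~2 and~3]{Ver17}. It concerns $X$ itself and not only its bimeromorphic class.

\begin{lemma}\label{orbit}
The points $s\in S_\F$ with $X_s\cong X$ are dense in $S_\F$.
\end{lemma}

\begin{proof}
Let $G=\mathrm{SO}^0(\Lambda'_\R)$, and let $G_\Z$ be its intersection with the monodromy group. Let $H\cong\mathrm{SO}^0(1,b_2-3)$ be the identity component of the stabilizer of $[\sigma]$. By Ratner's theorem, $G_\Z H$ is dense in $G$ \cite[Section~2]{Ver17}.

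Choose a nonzero $t\in H^{1,1}(X,\R)$ orthogonal to $\Pic(X)$, and a general K\"ahler class $\omega$. Translation along $t$ crosses no wall. So the K\"ahler cone contains a neighborhood, within the positive cone, of a point $\eta$ where $\omega+\R t$ leaves that cone.

Let $a\in H$ be a hyperbolic translation attracting towards $\eta$. Let $O$ be a small neighborhood of $1$ in the horospherical subgroup at its repelling point. Then $oa^j\omega$ is K\"ahler for $o\in O$ and large $j$. By Shah's theorem on expanding translates \cite{Sha}, the density of $G_\Z H$ implies that $\bigcup_{j\geq j_0}G_\Z Oa^j$ is dense for every $j_0$.

Up to scale, the period of any $X_s$ with $s\in S_\F$, together with a K\"ahler class, lies in the $G$-orbit of $([\sigma],\omega)$. It is therefore a limit of monodromy translates of $[\sigma]$ paired with K\"ahler classes of $X$. Being K\"ahler is an open condition in families, so the Torelli theorem gives the claim.
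\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\rrk(X)=2$, then $X$ is projective of Picard rank at least five. Meyer's theorem and Theorem~\ref{isotropic} apply.

Otherwise, take $X_0$ from Lemma~\ref{model}, and two distinct $\Gamma$-translates $f_1,f_2$ of its fibration. By Proposition~\ref{tube} and Lemma~\ref{orbit}, there are $s_j\to0$ with $X_{s_j}\cong X$, such that two fixed open sets $f_i^{-1}(V_i)$ consist of flexible points of every $X_{s_j}$.

Suppose that $X$ has nonflexible points. After passing to a subsequence, the corresponding closed sets converge in the Hausdorff metric to a nonempty set $Y\subset X_0$, disjoint from both $f_i^{-1}(V_i)$. A holomorphic disc in $X_0$ deforms to the $X_{s_j}$, with one point prescribed. So by Lemma~\ref{disc}, a disc whose boundary avoids $Y$ avoids $Y$ altogether.

Fibers of $f_1$ and $f_2$ meet, so the two open sets lie in one component $W$ of $X_0\setminus Y$. Let $x\in W$ lie on a smooth fiber of $f_i$. Thickening a path gives a disc in $W$, over the smooth locus of $f_i$, that contains $x$ and has a boundary arc in $f_i^{-1}(V_i)$. Choose a holomorphic section of the pullback of $T^*B$ to this disc, with any prescribed value at $x$, and very small on the rest of the boundary. Translating the disc by this section keeps its boundary in $W$. Hence $W$ contains the whole fiber through $x$.

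Consider the connected Zariski open set where the fibers of $f_1$ and $f_2$ are smooth and transversal. Nearby points of this set can be joined by moving first along one fiber and then along the other. So $W$ contains this set, and $Y$ lies in a proper analytic subset. A small general disc through a point of $Y$ now gives a contradiction. Thus all points of $X$ are flexible, and $X$ is Oka by Theorem~\ref{LAP}.
\end{proof}

\section{Applications and examples}\label{applications}

\begin{proof}[Proof of Corollary~\ref{decomposition}]
A finite \'etale cover is a product of a torus and of irreducible symplectic manifolds. The Oka property is preserved by products and descends along coverings \cite{For}.
\end{proof}

\begin{example}
Manifolds of $\mathrm{K3}^{[n]}$, generalized Kummer, $\mathrm{OG}_6$ and $\mathrm{OG}_{10}$ type have $b_2=23$, $7$, $8$ and $24$, respectively. All of them are therefore Oka. Each admits a surjective holomorphic map from $\C^{2n}$ that is \'etale at some preimage of every point \cite{For2}. In particular, the Kobayashi--Royden pseudometric and the Kobayashi--Eisenman pseudovolume vanish at every point, and every countable subset lies on a single entire curve.
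\end{example}

\begin{example}
Any holomorphic image of a manifold in Theorem~\ref{main} is an image of affine space. This applies to the singular quotients with $b_2=3,4,5$ in \cite[Examples~6.1 and~6.2]{KL}. It also applies to every primitive symplectic variety with $b_2\geq7$ that is resolved by an irreducible symplectic manifold. Our methods leave open whether the same holds for all primitive symplectic varieties.
\end{example}

\end{document}
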